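\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}

\title{The unsolvability of quadratic equations in $\Out(F_n)$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every large $n$, the group $\Out(F_n)$ has two conjugacy classes whose product is not recursive, and that no algorithm recognises its commutators. The same holds in $\Aut(F_n)$. Among orientable quadratic equations with coefficients, this leaves only the word problem and the conjugacy problem. We encode a word problem in the comparison of two monodromies on a surface, and use subfactor projections to control all the solutions of the resulting equation. For three conjugacy classes we also use a rigid local system in homology.
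\end{abstract}

\tableofcontents

\section{Introduction}

The conjugacy problem asks whether a product of two given conjugacy classes contains the identity. We show that in $\Out(F_n)$ the same question for three classes has no algorithmic answer.

\begin{thm}\label{thm:main}
There is an integer $n_0$ with the following property. Let $n\geq n_0$, and let $\Gamma$ be $\Out(F_n)$ or $\Aut(F_n)$.
\begin{enumerate}
\item There are two conjugacy classes $C,C'$ of $\Gamma$ for which membership in the product $CC'$ is undecidable.
\item For every $g\geq 1$, it is undecidable whether an element of $\Gamma$ is a product of $g$ commutators.
\end{enumerate}
\end{thm}

In particular, commutator length is not computable in $\Gamma$. Setting superfluous coefficients equal to $1$ gives the following.

\begin{cor}\label{cor:main}
Let $\Gamma$ be as above, and fix $g\geq0$ and $t\geq1$ with $2g+t\geq3$. No algorithm decides, given $c_1,\dots,c_t\in\Gamma$, whether the equation
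\begin{equation}\label{eq:quad}
[u_1,v_1]\cdots[u_g,v_g]\; z_1c_1z_1^{-1}\cdots z_tc_tz_t^{-1}=1
\end{equation}
has a solution in $\Gamma$.
\end{cor}

Equation \eqref{eq:quad} belongs to the oriented surface of genus $g$ with $t$ boundary circles. The corollary covers every such surface except the disc, which gives the word problem, and the annulus, which gives the conjugacy problem.

Much work has gone into the annulus. Conjugacy is decidable for atoroidal fully irreducible outer automorphisms by Sela \cite{Sela}, for irreducible ones by Los \cite{Los}, and for atoroidal ones by Dahmani \cite{Dah}. Linear growth is treated by Krsti\'c, Lustig and Vogtmann \cite{KLV}, and unipotent polynomial growth by Feighn and Handel \cite{FH}. Further classes are obtained in \cite{DT1,DT2,Bar}. Dahmani, Francaviglia, Martino and Touikan \cite{DFMT} solve the problem in the whole of $\Out(F_3)$. Theorem \ref{thm:main} shows that in large rank this programme cannot be continued to any other surface.

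In free and hyperbolic groups, by contrast, decidability does pass from the annulus to all surfaces \cite{Wicks,Cul,Ol}. Undecidability of the commutator problem is known in specially constructed groups, such as a nilpotent group of Roman'kov \cite{Rom}. In automorphism groups of free groups, the usual source of undecidability is Mihailova's subgroup of a product of two free groups \cite{Mih}; see for instance \cite{BMV}. This does not apply directly to \eqref{eq:quad}. Such equations are decidable in a product of free groups, and their unknowns range over all of $\Gamma$, with no constraint. Our main task is to choose coefficients that confine every solution.

The proof has the following ingredients.
\begin{itemize}
\item Two monodromies on a surface, for which equivalence under the mapping class group is undecidable (Proposition \ref{prop:test}). The idea of combining surface monodromies with Mihailova's subgroup goes back to Liberman and Teicher \cite{LT}.
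\item Subfactor projections \cite{BF2,T1}, sharpened as in \cite{BBFS}. From any solution they produce a system of disjoint arcs in the surface (Proposition \ref{prop:arcs}).
\item Coefficients for which these arcs are forced (Proposition \ref{prop:rigid}). They are analogues of the forms of Wicks and Culler \cite{Wicks,Cul}. Their letters are high powers of automorphisms of free factors, as in Taylor's construction of subgroups of $\Out(F_n)$ \cite{T2}.
\item For three conjugacy classes, a rigid local system in the sense of \cite{Katz}, which moves the problem to a finite cover of the pair of pants (Lemma \ref{lem:linear}).
\end{itemize}

\begin{ex}\label{ex:fibre}
Let $F=A*B_1*B_2$. An automorphism of $A*B_1$ and an automorphism of $A*B_2$, both preserving $A$, combine to an automorphism of $F$ exactly when they agree on $A$. Suppose that an equation has a solution on each $A*B_j$, unique up to the mapping class group. The two solutions can be combined exactly when the two monodromies that they induce on $A$ are equivalent. This is the shape of all our equations.
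\end{ex}

\begin{ex}
A product of many commutators in $\Aut(B)$ becomes a product of two commutators in $\Aut(F)$ as soon as $F$ contains enough disjoint copies of $B$ \cite{BIP}. So the uniqueness wanted in Example \ref{ex:fibre} fails in general. We have to prevent a solution from moving $B_j$ to a disjoint free factor. In positive genus we do this by a count of ranks, and in genus zero by homology.
\end{ex}

We do not solve any new case of the conjugacy problem. Our ranks are large: one can take $n_0=456$ in the first part of Theorem \ref{thm:main}, and we have not optimised the second. Small ranks, including rank $3$, and non-orientable equations are not treated.

Section \ref{sec:tools} sets up projections and constructs the arcs. Section \ref{sec:tests} builds the pairs of monodromies, and Section \ref{sec:rigid} proves the uniqueness statement. The two parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:genus} and \ref{sec:pants}.

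\section{Surfaces, projections and arcs}\label{sec:tools}

\subsection*{Notations}

\begin{nt}~
\begin{itemize}
\item Automorphisms act on the left, and $[u,v]=uvu^{-1}v^{-1}$.
\item $F$ is a free group with a fixed finite basis, and $R_0$ is the corresponding marked rose. Permutations of the basis fix $R_0$.
\item An automorphism is \emph{supported} on a subset $E$ of the basis if it preserves $\langle E\rangle$ and fixes the other basis elements. We extend automorphisms of $\langle E\rangle$ to $F$ in this way.
\item When $\Out(F)$ acts on free factors, these are taken up to conjugacy. An outer automorphism preserving a nontrivial free factor $Y$ has a well-defined restriction in $\Out(Y)$.
\end{itemize}
\end{nt}

\subsection*{Equations and surfaces}

A surface $\Sigma$ is compact, connected and oriented, with nonempty boundary and negative Euler characteristic. Each boundary circle carries one base point, and we use the same letter $b$ for the circle and the point. The oriented boundary loop at $b$ is $\partial_b$.

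A \emph{representation} of $\Sigma$ in a group assigns an element $\rho(\alpha)$ to each homotopy class of paths $\alpha$ between base points, so that $\rho(\alpha\beta)=\rho(\alpha)\rho(\beta)$. Equation \eqref{eq:quad} has a solution if and only if the corresponding surface has a representation with boundary values $\rho(\partial_b)$ equal to $c_1,\dots,c_t$. The group $\Mod(\Sigma)$ of mapping classes fixing the boundary pointwise acts on representations, and preserves boundary values.

A \emph{spine} of $\Sigma$ is a finite graph $\cG$ without vertices of valence one, together with a map $\partial\Sigma\to\cG$ whose mapping cylinder is $\Sigma$. We require that base points go to vertices and that each $\partial_b$ goes to a cyclically reduced edge loop. These loops cross every edge twice in total, in opposite directions. A \emph{labelling} assigns group elements to the oriented edges, with inverse elements on opposite edges. It defines a representation, denoted by the same letter.

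\subsection*{Subfactor projections}

Let $Y$ be a proper free factor of $F$ of rank at least $3$, and let $\cF(Y)$ be its free factor complex, which is hyperbolic \cite{BF1}. For a marked rose $R$, let $\pi_Y(R)\subset\cF(Y)$ be the set of factors carried by subgraphs of the core of the $Y$-cover of $R$.

Two free factors are \emph{disjoint} if they are carried by disjoint subgraphs of a marked graph. They \emph{overlap} if they are not disjoint and neither is conjugate into the other. If $Z$ overlaps $Y$, let $\pi_Y(Z)$ be the union of the sets $\pi_Y(R)$ over the roses in which a subgraph carries $Z$. Write $d_Y(X,X')$ for the diameter of $\pi_Y(X)\cup\pi_Y(X')$. These constructions are $\Out(F)$-equivariant.

\begin{thm}[Bestvina--Feighn \cite{BF2}, Taylor {\cite[Theorem 1.1]{T1}}]\label{thm:proj}
There is $D>0$, depending only on the rank of $F$, such that the sets $\pi_Y(R)$ and $\pi_Y(Z)$ have diameter at most $D$, and
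\[\min\{d_Y(Z,R),\,d_Z(Y,R)\}\leq D\]
for all overlapping factors $Y,Z$ of rank at least $3$ and all marked roses $R$.
\end{thm}

\begin{lem}\label{lem:support}
If $\gamma$ is supported on $E$, and $Y$ is not conjugate into $\langle E\rangle$, then $d_Y(R_0,\gamma R_0)\leq 2D$.
\end{lem}

\begin{proof}
Collapsing the petals of $R_0$ that belong to $E$ gives a $\gamma$-invariant free splitting, in which $Y$ is not elliptic. So the two cores collapse onto the same nontrivial splitting of $Y$. Collapse further to a one-edge splitting. Its vertex groups lie in both $\pi_Y(R_0)$ and $\pi_Y(\gamma R_0)$.
\end{proof}

The lemma applies to elementary Nielsen moves, for every $Y$. Hence, for each fixed $\gamma$, the number $d_Y(R_0,\gamma R_0)$ is bounded independently of $Y$.

\begin{defn}
An \emph{overlapping family} is a set $\cC$ of proper free factors of the same rank $r\geq3$, any two of which overlap.
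\end{defn}

Disjoint factors span independent subspaces of $H_1(F;\Q)$. This gives the two examples that we need:
\begin{itemize}
\item all factors of rank $r$, when $2r$ exceeds the rank of $F$;
\item all factors that span a given subspace of $H_1(F;\Q)$.
\end{itemize}

Given $\cC$, let $\mathbf Y$ be the union of $\cC$ with the set of marked roses. To a rose $R$ we associate a one-point space, so that $d_R=0$.

\begin{lem}\label{lem:axioms}
Let $\theta=10D$. For distinct $X,Y,Z\in\mathbf Y$, if $d_Y(X,Z)>\theta$ then $d_X(Y,Z)\leq\theta$. For given $X,Z$, only finitely many $Y$ satisfy $d_Y(X,Z)>\theta$.
\end{lem}

\begin{proof}
Replacing a factor by a rose that carries it changes a projection distance by at most $D$. The first assertion therefore follows from Theorem \ref{thm:proj}.

For the second, it is enough to bound the number of $Y\in\cC$ with $d_Y(R,R')>6D$, for two roses $R,R'$. Join $R$ to $R'$ by a sequence of Nielsen moves. For each such $Y$, let $R_Y$ be the first rose of the sequence with $d_Y(R,R_Y)>2D$. By Lemma \ref{lem:support}, we also have $d_Y(R_Y,R')>2D$.

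Suppose that $R_Y=R_Z$ with $Y\neq Z$. By Theorem \ref{thm:proj} we may assume that $d_Y(Z,R_Y)\leq D$. Then $d_Y(Z,R)$ and $d_Y(Z,R')$ exceed $D$, so $d_Z(Y,R)$ and $d_Z(Y,R')$ are at most $D$. This contradicts $d_Z(R,R')>6D$. So $Y\mapsto R_Y$ is injective.
\end{proof}

Thus $\mathbf Y$ satisfies the projection axioms of \cite{BBF}, and the following applies. Put $\theta'=11\theta$.

\begin{thm}[{\cite[Theorem 4.1, Lemma 2.2, Proposition 2.3]{BBFS}}]\label{thm:strong}
There are functions $d'_Y$, invariant under the stabiliser of $\cC$ in $\Out(F)$, with $|d'_Y-d_Y|\leq2\theta$. They are symmetric, they satisfy the triangle inequality and $d'_Y(X,X)\leq\theta'$, and
\begin{equation}\label{eq:strong}
d'_Y(X,Z)>\theta'\quad\Longrightarrow\quad d'_Z(X,\cdot)=d'_Z(Y,\cdot).
\end{equation}
For roses $R,R'$, the set $S(R,R')=\{Y\in\cC: d'_Y(R,R')>2\theta'\}$ is finite. It is totally ordered by setting $Y<Y'$ when $d'_Y(R,Y')>\theta'$, and exchanging $R$ with $R'$ reverses the order. If $Y<Y'$, then
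\[d'_{Y'}(Y,\cdot)=d'_{Y'}(R,\cdot)\quad\text{and}\quad d'_Y(Y',\cdot)=d'_Y(R',\cdot).\]
\end{thm}

\subsection*{Arcs}

A surface of genus $g$ with $t$ boundary circles can be cut into $4g+3t-4$ triangles, using only the base points as vertices. Let $E_\Sigma$ be six times this number.

\begin{prop}\label{prop:arcs}
Let $\rho$ be a representation of $\Sigma$ in $\Out(F)$. Let $\cC_b$ be overlapping families such that $\rho(\alpha)\cC_{b'}=\cC_b$ for every path $\alpha$ from $b$ to $b'$. For $Y\in\cC_b$ define the \emph{angle}
\[\angle_b(Y)=d_Y(R_0,\rho(\partial_b)R_0).\]
There is a finite set $S_b\subset\cC_b$, containing all factors of angle greater than $24\theta$, whose elements can be marked as distinct points of the circle $b$ away from the base point. There is also a family of disjoint proper arcs with marked endpoints, and the following hold.
\begin{enumerate}
\item If $Y,Y'\in S_b$ and $d_Y(R_0,Y')>13\theta$, then $Y$ comes before $Y'$ along $\partial_b$.
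\item All but at most $E_\Sigma$ marked points are endpoints of arcs.
\item If an arc joins $Y\in S_b$ to $Y'\in S_{b'}$, then
\[|\angle_b(Y)-\angle_{b'}(Y')|\leq4\theta\quad\text{and}\quad\rho(\beta)Y'=Y.\]
Here $\beta$ follows $\partial_b$ from $b$ to $Y$, crosses the arc, and follows $\partial_{b'}$ backwards from $Y'$ to $b'$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a base point $b_1$, and apply Theorem \ref{thm:strong} to $\cC=\cC_{b_1}$. Triangulate $\Sigma$ as above. The vertices of the universal cover are the classes of paths $\alpha$ from $b_1$ to a base point, and we give $\alpha$ the rose $\rho(\alpha)R_0$. On an edge whose ends have roses $R,R'$, mark one point for each element of $S(R,R')$, in order. We do this equivariantly.

We next match the marked points inside a triangle, following the proof of \cite[Lemma 3.6]{BBFS}. Let its roses be $R,R',R''$. Say that $Y$ \emph{faces} $R$ if $d'_Y(R',\cdot)=d'_Y(R'',\cdot)$. The factors facing $R$ are the same in $S(R,R')$ and in $S(R,R'')$. They have the same order and the same value of $d'_Y$ on the two sides.

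Suppose that $Y<Y'$ in $S(R,R')$ and that $d'_{Y'}(R,R'')>\theta'$. Then $d'_{Y'}(Y,R'')>\theta'$, so \eqref{eq:strong} gives
\[d'_Y(R'',\cdot)=d'_Y(Y',\cdot)=d'_Y(R',\cdot).\]
Thus $Y$ faces $R$. This applies whenever $Y'$ faces $R$, so the factors facing $R$ form an initial segment of $S(R,R')$. Symmetrically, those facing $R'$ form a final segment. No factor faces both, since $d'_Y(R,R)\leq\theta'$.

Every $Y'\in S(R,R')$ satisfies $d'_{Y'}(R,R'')>\theta'$ or $d'_{Y'}(R',R'')>\theta'$. So either all its predecessors face $R$, or all its successors face $R'$. It follows that at most two factors on this side face neither end.

Around each corner, join by parallel segments the two marks of each factor facing that corner. The segments are disjoint, and they descend to a compact $1$-manifold in $\Sigma$. It misses, or stops at, at most six marked points in each triangle. Keep the components that have both ends on $\partial\Sigma$. This gives (2).

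A lift of $\partial_b$ starting at $\alpha$ carries a set of factors $\rho(\alpha)S_b$, where $S_b\subset\cC_b$ does not depend on $\alpha$. Along a lifted arc, neither the factor nor its value of $d'_Y$ changes. Since $|d'_Y-d_Y|\leq2\theta$, the remaining assertions follow.
\end{proof}

\section{Monodromies that encode a word problem}\label{sec:tests}

Fix a finite presentation $\Lambda=\langle X_0\mid\mathcal R\rangle$ with unsolvable word problem. From now on $w$ is a word in $X_0^{\pm1}$, and $w=1$ means equality in $\Lambda$.

\begin{defn}\label{def:test}
A \emph{test} on $\Sigma$ consists of a spine, a free group $A$ of finite rank, a subgroup $Q<\Aut(A)$ that injects in $\Out(A)$, and labellings $\tau$ and $\tau_w$ with values in $Q$. We require that $\tau_w$ is computable from $w$, and that, for a distinguished base point $b_1$:
\begin{enumerate}[(T1)]
\item $\tau_w(\partial_b)=\tau(\partial_b)$ for all $b$;
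\item if $w=1$, then $\tau_w=\tau\circ\varphi$ for some $\varphi\in\Mod(\Sigma)$;
\item if $w\neq1$, then $\tau_w(\pi_1(\Sigma,b_1))\neq\tau(\pi_1(\Sigma,b_1))$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:test}~
\begin{enumerate}[(a)]
\item For some $d\geq3$ there is a test on the sphere with $d+2$ holes, in which $A$ has rank $4$ and $Q$ acts trivially on $H_1(A)$. Each circle $b\neq b_1$ shares an edge of the spine with $b_1$, and $\tau_w$ agrees with $\tau$ on every edge of $\partial_b$.
\item For every $g\geq1$ there is a test on the surface of genus $g$ with one boundary circle. The groups $A$ and $Q$ do not depend on $g$.
\end{enumerate}
\end{prop}

\subsection*{Mihailova's subgroup}

Let $X=X_0\sqcup\{x\}$ and $Q_1=F(X)\times F(X)$. Let $M<Q_1$ consist of the pairs whose two entries are equal in $\Lambda*\langle x\rangle$. By \cite{Mih}, $M$ is generated by the pairs $(y,y)$ for $y\in X$ and $(u,1)$ for $u\in\mathcal R$. Call these generators $m_1,\dots,m_\mu$, with $m_1=(x,x)$. Put $q_w=(w,1)$. Then
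\begin{equation}\label{eq:mih}
w=1\ \Longrightarrow\ q_w\in M,\qquad\quad w\neq1\ \Longrightarrow\ [q_w,m_1]\notin M.
\end{equation}

Let $A_1$ be free on $a_1,\dots,a_4$, and embed $F(X)$ in $\langle a_1,a_2\rangle$. We let $(u,v)\in Q_1$ fix $a_1,a_2$ and send $a_3,a_4$ to $u^{-1}a_3u$, $v^{-1}a_4v$. This embeds $Q_1$ in $\Out(A_1)$, with trivial action on homology. The wreath product of $Q_1$ with a finite permutation group acts on a free product of copies of $A_1$, and also injects in its outer automorphism group.

\subsection*{Planar surfaces}

\begin{proof}[Proof of Proposition \ref{prop:test}(a)]
Take $A=A_1$, $Q=Q_1$ and $d=\mu+1$. The spine is a planar graph with a central vertex and $\mu+2$ stems, each ending in a loop. The circle $b_1$ is the outer one, based at the centre. Each inner circle runs along one loop and is based at the end of its stem.

Both labellings give the loops, in order, the labels
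\[m_1,\ \dots,\ m_\mu,\ m_1,\ m_1^{-1}.\]
The stems have trivial labels, except that $\tau_w$ gives the label $q_w$ to the last two. Condition (T1) is clear. The image of $\tau$ is $M$, while that of $\tau_w$ contains $q_wm_1q_w^{-1}$. So (T3) follows from \eqref{eq:mih}.

Let $\Delta$ be the disc with two holes that surrounds the last two inner circles. Its outer boundary has trivial $\tau$-value. Push $\Delta$ once around a loop $\gamma$ among the other holes. A path that avoids $\Delta$ changes by insertions of conjugates of this outer boundary, so it keeps its value. In a path entering $\Delta$, a copy of $\gamma^{\pm1}$ is inserted as well. The value $\tau(\gamma)$ can be any element of $M$, and this gives (T2).
\end{proof}

\subsection*{Positive genus}

A torus has no room for the push used above. We replace it with the maps that forget a strand of a braid, as in Asada's proof of the congruence subgroup property for $\Aut(F_2)$ \cite{Asada}. We first need a version of $M$ with two generators.

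\begin{lem}\label{lem:twogen}
For some $p$, the group $Q_2=Q_1\wr\Z/p$ contains a two-generator subgroup $H$ and elements $z_w$, computable from $w$, such that $z_w\in[H,H]$ if $w=1$, and $z_w\notin H$ if $w\neq1$.
\end{lem}

\begin{proof}
Take $p=2^{\mu+2}$. Let $u$ be the element of the base group with entry $m_j$ at position $2^j$, for $1\leq j\leq\mu$, and trivial entries elsewhere. Let $H$ be generated by $u$ and $\Z/p$, so that $H<M\wr\Z/p$.

Let $u_j$ be the translate of $u$ that has position $2^j$ moved to $0$. The differences $2^i-2^j$, for $i\neq j$, are distinct modulo $p$. So the supports of two distinct translates $u_i,u_j$ meet only at $0$, and $[u_i,u_j]$ is $[m_i,m_j]$ placed at $0$. Conjugating by the $u_j$ shows that $[H,H]$ contains $[M,M]$ placed at $0$. Let $z_w$ be $[q_w,m_1]$ placed at $0$, and apply \eqref{eq:mih}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:test}(b)]
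Let $s_1,s_2,s_3$ be the standard generators of the braid group on four strands. Put $\xi=s_3s_1^{-1}$ and $\zeta=s_2\xi s_2^{-1}$. The subgroup $L=\langle\xi,\zeta\rangle$ is free of rank $2$ (see \cite{DFG}), and conjugation acts on it by
\[s_1:(\xi,\zeta)\mapsto(\xi,\xi^{-1}\zeta),\qquad s_2:(\xi,\zeta)\mapsto(\zeta,\zeta\xi^{-1}\zeta).\]
Both automorphisms fix $\delta=[\zeta^{-1},\xi]$. Identify $L$ with the fundamental group of the one-holed torus, with boundary $\delta$. Then $\langle s_1,s_2\rangle$ acts on $L$ by mapping classes.

The image of $L$ in $S_4$ is the Klein four-group $V$. Let $P_4$ be the pure braid group, and let $P_3=P_4\cap\langle s_1,s_2\rangle$. Let $\operatorname{pr}:P_4\to P_3$ forget the fourth strand. The quotient of $P_3$ by its centre is free of rank $2$, so there is an epimorphism $\vartheta:P_3\to H$ that kills the centre. Induce $\vartheta\circ\operatorname{pr}$ from $P_4$ to $LP_4$. This gives a homomorphism
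\[\Omega:LP_4\longrightarrow H\wr V\ <\ Q:=Q_2\wr V.\]
For $\omega\in P_4$, the element $\Omega(\omega)$ lies in the base group. Its entries are $\vartheta(\operatorname{pr}(l\omega l^{-1}))$, where $l$ runs over coset representatives of $P_4$, starting with $l=1$.

We make two observations.
\begin{itemize}
\item If $\omega\in[P_3,P_3]$, then $\Omega(\omega)=(\vartheta(\omega),1,1,1)$. Indeed, for $l\neq1$ the braid $\operatorname{pr}(l\omega l^{-1})$ is conjugate to the result of forgetting one of the first three strands of $\omega$. On $P_3$, that operation has abelian image.
\item The first entry of $\Omega(\delta)$ is trivial. Indeed $\delta$ is pure and commutes with $P_3$, so $\operatorname{pr}(\delta)$ is central in $P_3$.
\end{itemize}

Let $\tau=\Omega|_L$, and let $\tau_w$ be its conjugate by $(z_w,1,1,1)$. The second observation gives (T1). If $w=1$, write $z_w=\vartheta(\omega)$ with $\omega\in[P_3,P_3]$. Then $\tau_w$ is $\tau$ precomposed with conjugation by $\omega$, which gives (T2). If $w\neq1$, then $\tau_w(\xi)$ has an entry in $z_wH$, because $\xi$ moves the first coordinate. So $\tau_w(\xi)\notin H\wr V$, which gives (T3).

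For genus $g$, take as spine the standard rose with $2g$ petals, and label the additional handles trivially. Finally, $Q$ is a wreath product of $Q_1$ with a finite permutation group, which provides $A$.
\end{proof}

\section{The case of an invariant overlapping family}\label{sec:rigid}

In this section $A=\langle a_1,\dots,a_k\rangle$ and $B=\langle y_1,\dots,y_r\rangle$ are generated by disjoint parts of the basis of $F$, with $k\geq2$ and $r\geq2k+2$. We fix a subgroup $Q<\Aut(A)$. We lift a labelling in $Q$ to a representation in $\Aut(A*B)$ that can be recovered from its boundary values.

\subsection*{Two automorphisms}

\begin{lem}\label{lem:f}
There is $f\in\Aut(B)$, acting trivially on $H_1(B)$ and with translation length $\lambda>0$ on $\cF(B)$, that has the following property. For any two nonempty bounded sets $U,U'\subset\cF(B)$ and all sufficiently large $|j|$, only the identity of $\Out(B)$ preserves both $U$ and $f^jU'$.
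\end{lem}

\begin{proof}
Fully irreducible elements are loxodromic and WPD on $\cF(B)$ \cite{BF1}. Such an element $f$ lies in a unique maximal virtually cyclic subgroup $E(f)$. The kernel of the action of $\Out(B)$ on homology contains fully irreducible elements and is not virtually cyclic. By \cite[Section 5]{AMS}, it contains such an element with $E(f)=\langle f\rangle\times J$, where $J$ is the largest finite subgroup that this kernel normalises. Now $J$ is normal in $\Out(B)$, so it is trivial, as $r\geq3$.

An element that moves two sufficiently distant points of an orbit of $f$ by a given bounded amount lies in $E(f)$ \cite[Section 6.1]{DGO}. If it also preserves a bounded set, it is not a nonzero power of $f$.
\end{proof}

Define $\kappa\in\Aut(A*B)$ by
\[y_{2i-1}\mapsto a_iy_{2i-1}a_i^{-1},\qquad y_{2i}\mapsto a_iy_{2i}a_i^{-1}\qquad(1\leq i\leq k),\]
with all other generators fixed. Let $G=\langle Q,f,\kappa\rangle<\Aut(A*B)$. It preserves $A$ and the normal closure of $B$, and restriction to $A$ is a retraction $G\to Q$. All factors in the orbit $G\cdot B$ span the same subspace of homology, so they form an overlapping family.

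The subgroups $B$ and $\kappa B$ are distinct and both contain $y_{r-1},y_r$. By malnormality they are not conjugate.

\subsection*{Letters}

Let $\tau$ be a labelling in $Q$ of a spine $\cG_0$ of $\Sigma$. Subdivide each edge by $\ell\geq4E_\Sigma+4$ new vertices, called \emph{interior}, to get $\cG$. Orient the edges of $\cG_0$. Put the label of each on its first sub-edge, and label the other sub-edges trivially.

Give the half-edges $\eta$ of $\cG$ exponents $\nu(\eta)=N\cdot3^{j(\eta)}$, where the $j(\eta)$ are distinct positive integers and $N$ is large. For a positively oriented edge $e$, with initial and terminal half-edges $\eta,\eta'$, put
\[\sigma(e)=f^{\nu(\eta)}\,\tau(e)\,\kappa\,f^{-\nu(\eta')}\in G.\]
This defines a labelling $\sigma$ whose restriction to $A$ is $\tau$.

The integer $N$ is always chosen last. The notation $O(1)$ stands for a quantity bounded in terms of $F$, $f$ and $\cG$, independently of $N$ and of $\tau$. The paths that we consider have length $O(1)$.

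For a reduced edge path $\alpha=e_1\cdots e_L$ we have
\begin{equation}\label{eq:word}
\sigma(\alpha)=f^{M_0}h_1f^{M_1}\cdots h_Lf^{M_L},
\end{equation}
where each $h_i$ has the form $(q\kappa)^{\pm1}$ with $q\in Q$. The \emph{letters} of $\alpha$ are the free factors
\[Y_i=\sigma(e_1\cdots e_i)B=f^{M_0}h_1\cdots f^{M_{i-1}}h_iB\qquad(0\leq i\leq L).\]
The letter $Y_i$ belongs to the $i$-th vertex of the path, and its \emph{weight} is $|M_i|$. At an end of the path, this is the exponent of one half-edge. At a turn, it is the difference of two exponents.

An interior vertex $v$ has only one turn, whose weight we denote by $\wt(v)$. A difference of two distinct powers of $3$ determines them, and is not itself a power of $3$. So all weights are at least $N$, and \emph{every weight that does not come from the turn at $v$ differs from $\wt(v)$ by at least $N$}.

\begin{lem}\label{lem:letters}
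For $N$ large, the letters of a reduced path are pairwise distinct. An element of $\Out(F)$ that fixes four consecutive letters has a representative which is the identity on $A*B$.
\end{lem}

\begin{proof}
The group $Q$ acts trivially on $B$. So each of $\pi_B(h_i^{\pm1}B)$ is one of the two bounded sets $\pi_B(\kappa^{\pm1}B)$. Translating $Y_i$ to $B$ gives, for $0<i<L$,
\[d_{Y_i}(Y_{i-1},Y_{i+1})=d_B(h_i^{-1}B,\,f^{M_i}h_{i+1}B)=\lambda|M_i|+O(1).\]
We may assume that this exceeds $2\theta$. Fix $i$. We show by induction on $j>i$ that $Y_j\neq Y_i$ and $d_{Y_j}(Y_i,Y_{j-1})\leq\theta$. The case $j=i+1$ is clear. If the claim holds for $j$, then $d_{Y_j}(Y_i,Y_{j+1})>\theta$. So $Y_{j+1}\neq Y_i$, and Lemma \ref{lem:axioms} completes the step.

Suppose that $\Phi$ fixes $Y_{i-1},Y_i,Y_{i+1},Y_{i+2}$. Its restriction to $Y_i$ preserves the projections of $Y_{i-1}$ and $Y_{i+1}$, so it is trivial by Lemma \ref{lem:f}. The same holds for $Y_{i+1}$. The pair $\{Y_i,Y_{i+1}\}$ is a $G$-translate of $\{B,\kappa B\}$, and $G$ preserves $A*B$. So we may assume that it equals this pair.

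Choose $\phi\in\Phi$ equal to the identity on $B$. On $\kappa B$ it is conjugation by an element of $F$. That element commutes with $y_{r-1}$ and $y_r$, so it is trivial. Therefore $a_j^{-1}\phi(a_j)$ commutes with $y_{2j-1}$ and $y_{2j}$, and $\phi(a_j)=a_j$ for all $j$.
\end{proof}

The next lemma computes angles. It allows several copies of $B$ in $F$.

\begin{lem}\label{lem:angles}
Let $c=\gamma_1\cdots\gamma_m\in\Aut(F)$, with $m=O(1)$. Suppose that each $\gamma_i$ is of one of the following kinds:
\begin{enumerate}[(i)]
\item an element of a fixed finite set;
\item an automorphism supported on fewer than $r$ basis elements;
\item a copy of some power $f^{M}$, supported on a set $E$ of $r$ basis elements.
\end{enumerate}
To a term of kind (iii) associate the factor $\gamma_1\cdots\gamma_{i-1}\langle E\rangle$, and suppose that these factors are distinct. Let $Y$ be a free factor of rank $r$. Then $d_Y(R_0,cR_0)=\lambda|M|+O(1)$ if $Y$ is associated to a term $f^M$, and $d_Y(R_0,cR_0)=O(1)$ otherwise.
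\end{lem}

\begin{proof}
Put $u=\gamma_1\cdots\gamma_{i-1}$. Then
\[d_Y(uR_0,u\gamma_iR_0)=d_{u^{-1}Y}(R_0,\gamma_iR_0).\]
A free factor of rank $r$ that is conjugate into a free factor of rank at most $r$ is conjugate to it. So, by Lemma \ref{lem:support}, this distance is $O(1)$ unless $Y$ is associated to $\gamma_i$. In that case it is $\lambda|M|+O(1)$. Now use the triangle inequality.
\end{proof}

Apply this to the prefix of \eqref{eq:word} that ends with $h_j$. It sends $R_0$ to a rose carrying $Y_j$. Hence
\begin{equation}\label{eq:order}
d_{Y_i}(R_0,Y_j)=\lambda|M_i|+O(1)\qquad\text{for }i<j.
\end{equation}

\subsection*{Rigidity}

\begin{defn}
Let $\cC\supset G\cdot B$ be an overlapping family. An automorphism $c$ of $F$ \emph{reads} a reduced path $\alpha$ if it preserves $A*B$, restricts there to $\sigma(\alpha)$, and satisfies, for $Y\in\cC$,
\[d_Y(R_0,cR_0)=\begin{cases}\lambda|M_i|+O(1)&\text{if $Y$ is the letter $Y_i$ of $\alpha$,}\\ O(1)&\text{if $Y$ is not a letter of $\alpha$.}\end{cases}\]
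\end{defn}

In the applications the implied constants come from Lemma \ref{lem:angles}, so they are fixed before $N$.

\begin{prop}\label{prop:rigid}
Let $N$ be large. Let $\rho$ be a representation of $\Sigma$ in the stabiliser of $\cC$ in $\Out(F)$. Suppose that each $\rho(\partial_b)$ has a representative that reads $\partial_b$. Then there is $\varphi\in\Mod(\Sigma)$ such that, for every path $\alpha$ between base points, $\rho(\varphi\alpha)$ preserves $A*B$ and restricts to the outer class of $\sigma(\alpha)$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:arcs}. All letters of $\partial_b$ are marked on the circle $b$. By \eqref{eq:order} they appear in their natural order.

The boundary loops pass twice through an interior vertex $v$. This gives two marked points $Y_v,Y'_v$, and these are the only marked points whose angle is $\lambda\wt(v)+O(1)$. So an arc starting at one of them ends at the other. Such an arc exists for all but at most $E_\Sigma$ interior vertices. Since $\ell\geq4E_\Sigma+4$, each edge of $\cG_0$ contains four consecutive interior vertices for which it exists. Choose four on each edge, and let $\mathcal A$ be the corresponding system of arcs.

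The preimages of the chosen vertices under the projection $\Sigma\to\cG$ form another arc system $\mathcal A_0$, which cuts $\Sigma$ into discs. The two systems have their endpoints in the same order on each circle, and pair them in the same way. After an isotopy fixing the base points, the endpoints coincide. As $\Sigma$ is oriented, the identity of $\partial\Sigma$ extends to a homeomorphism between regular neighbourhoods of $\partial\Sigma\cup\mathcal A_0$ and $\partial\Sigma\cup\mathcal A$.

The complements of these neighbourhoods have the same Euler characteristic and the same number of boundary circles, and they have no closed components. The first is a union of discs, so the second is too. The homeomorphism therefore extends to $\varphi\in\Mod(\Sigma)$, taking $\mathcal A_0$ to $\mathcal A$.

Let $e$ be an edge of $\cG_0$. Its four arcs in $\mathcal A_0$ are parallel, so they define the same path class $\beta_e$, by the rule of Proposition \ref{prop:arcs}(3). For each of the four vertices $v$ we have
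\[\sigma(\beta_e)Y'_v=Y_v\qquad\text{and}\qquad\rho(\varphi\beta_e)Y'_v=Y_v.\]
The first equality is the definition of the letters, and the second is Proposition \ref{prop:arcs}(3). So $\sigma(\beta_e)^{-1}\rho(\varphi\beta_e)$ fixes four consecutive letters. By Lemma \ref{lem:letters}, the conclusion holds for $\beta_e$.

It also holds for the loops $\partial_b$, by hypothesis. Since $\mathcal A_0$ cuts $\Sigma$ into discs, every path class is a product of the $\beta_e$, the $\partial_b$ and their inverses.
\end{proof}

\subsection*{Combining two lifts}

Suppose that we are given a test on $\Sigma$, and two free groups $B_1,B_2$ of rank at least $2k+2$, where $k$ is the rank of $A$. The construction above gives groups $G_j<\Aut(A*B_j)$. Let $\sigma_1$ be the lift of $\tau$ to $G_1$, and let $\sigma_2$ be the lift of $\tau_w$ to $G_2$. We use the same $N$, and disjoint sets of integers $j(\eta)$, for the two lifts. We call them the two \emph{levels}.

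If $g_1\in G_1$ and $g_2\in G_2$ have the same restriction $q$ to $A$, let $g_1\star g_2$ be the automorphism of $A*B_1*B_2$ that restricts to $g_j$ on $A*B_j$. Then
\begin{equation}\label{eq:star}
g_1\star g_2=(g_2q^{-1})\,g_1,
\end{equation}
and $g_2q^{-1}$ is the identity on $A*B_1$. By (T1) we can define
\[\hat c_b=\sigma_1(\partial_b)\star\sigma_2(\partial_b).\]
This automorphism is computable from $w$, because $f$ and $N$ are fixed.

\begin{lem}\label{lem:positive}
If $w=1$, there is a representation of $\Sigma$ in $\Aut(A*B_1*B_2)$ with boundary values $\hat c_b$.
\end{lem}

\begin{proof}
Take $\varphi$ as in (T2), and send $\alpha$ to $\sigma_1(\varphi\alpha)\star\sigma_2(\alpha)$.
\end{proof}

\section{Commutators: large free factors}\label{sec:genus}

Fix $g\geq1$, and take the test of Proposition \ref{prop:test}(b). Let $b$ be the only boundary circle. Put $r_2=2k+2$. For $n>2(k+r_2)$, put $r_1=n-k-r_2$, and write
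\[F=F_n=A*B_1*B_2,\]
with $B_j$ of rank $r_j$. The bound on $n$ does not depend on $g$.

\begin{prop}\label{prop:genus}
Let $N$ be large. If $w=1$, then $\hat c_b$ is a product of $g$ commutators in $\Aut(F)$. If its outer class is a product of $g$ commutators in $\Out(F)$, then $w=1$.
\end{prop}

\begin{proof}
The first assertion is Lemma \ref{lem:positive}. For the second, let $\rho$ be a representation of $\Sigma$ in $\Out(F)$ with boundary value $\hat c_b$.

Since $2r_1>n$, the set of all factors of rank $r_1$ is an overlapping family, and it is invariant under $\Out(F)$. In the expression \eqref{eq:star} for $\hat c_b$, the first term is supported on $k+r_2<r_1$ basis elements, and it fixes the letters of $\sigma_1$. By Lemmas \ref{lem:letters} and \ref{lem:angles}, $\hat c_b$ reads $\partial_b$ at level $1$.

By Proposition \ref{prop:rigid}, every $\rho(\alpha)$ has a representative that restricts on $A*B_1$ to an element of $G_1$. Moreover, $\rho(\pi_1\Sigma)$ preserves $A$, and induces on it the subgroup $\tau(\pi_1\Sigma)$ of $\Out(A)$.

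These representatives preserve the normal closure of $B_1$ in $F$. So $\rho$ descends to a representation $\bar\rho$ in the outer automorphism group of
\[F/\langle\!\langle B_1\rangle\!\rangle=A*B_2.\]
It induces the same outer automorphisms of $A$ as $\rho$ does, and its boundary value is $\sigma_2(\partial_b)$.

In $A*B_2$, the set of all factors of rank $r_2$ is an overlapping family, because $r_2>k$. By Lemmas \ref{lem:letters} and \ref{lem:angles}, $\sigma_2(\partial_b)$ reads $\partial_b$ at level $2$. Proposition \ref{prop:rigid} now shows that $\bar\rho(\pi_1\Sigma)$ induces the subgroup $\tau_w(\pi_1\Sigma)$ on $A$.

Since $Q$ injects in $\Out(A)$, we conclude that $\tau$ and $\tau_w$ have the same image. By (T3), $w=1$.
\end{proof}

This proves the second part of Theorem \ref{thm:main}, for both groups.

\section{Three conjugacy classes: homology}\label{sec:pants}

The mapping class group of a pair of pants $P$ is generated by boundary twists, which is too little for a test. We therefore place the test on a cover of $P$. Throughout this section we use the test and the integer $d$ of Proposition \ref{prop:test}(a).

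\subsection*{A rigid local system}

Let $p_1,p_2,p_3$ be the base points of $P$, and let $\partial_1,\partial_2,\partial_3$ be its boundary loops. The group $\pi=\pi_1(P,p_1)$ is generated by $\gamma_1=\partial_1$ and conjugates $\gamma_2,\gamma_3$ of $\partial_2,\partial_3$, with $\gamma_1\gamma_2\gamma_3=1$. Map $\pi$ onto $S_d$ by
\[\gamma_1\mapsto(2\ 3\ \cdots\ d),\qquad\gamma_2\mapsto(1\ 2).\]
Then $\gamma_3$ maps to a $d$-cycle. Let $\Q^d$ be the permutation module.

\begin{lem}\label{lem:linear}
Let $W_0=(\Q^d)^m\oplus\Q^{m'}$, with trivial action on the last summand. Let $W$ be a rational representation of $\pi$ in which each $\gamma_i$ acts by a linear map conjugate to its action on $W_0$. Then $W\cong W_0$.
\end{lem}

\begin{proof}
For representations $V',V''$ put
\[\chi(V',V'')=\sum_{i=1}^3\dim\Hom(V',V'')^{\gamma_i}-\dim\Hom(V',V'').\]
This is symmetric and additive under direct sums, and it depends only on the conjugacy classes of the actions of the $\gamma_i$. Scott's inequality \cite{Scott}, applied to $\Hom(V',V'')$, says that
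\[\chi(V',V'')\leq\dim\Hom_\pi(V',V'')+\dim\Hom_\pi(V'',V').\]

The elements $\gamma_1,\gamma_2,\gamma_3$ have respectively $2$, $d-1$ and $1$ orbits on points. They have $d+2$, $d^2-2d+2$ and $d$ orbits on ordered pairs. Hence
\[\chi(\Q,\Q)=\chi(\Q,\Q^d)=2,\qquad\chi(\Q^d,\Q^d)=4.\]
Write $\Q^d=\Q\oplus V_0$, with $V_0$ absolutely irreducible. Then $\chi(\Q,V_0)=0$ and $\chi(V_0,V_0)=2$. So $\chi(V_0,W)=2m$ and $\chi(\Q,W)=2(m+m')$.

For $V'=V_0$ or $\Q$, each of $\dim\Hom_\pi(V',W)$ and $\dim\Hom_\pi(W,V')$ is at most the multiplicity of $V'$ as a composition factor of $W$. By Scott's inequality these multiplicities are at least $m$ and $m+m'$. Since $\dim W=\dim W_0$, all the inequalities are equalities. So the socle of $W$ is $V_0^m\oplus\Q^{m+m'}$, and it is the whole of $W$.
\end{proof}

\subsection*{The three classes}

The degree $d$ cover of $P$ given by this action has Euler characteristic $-d$ and $d+2$ boundary circles. It is therefore planar, and we identify it with the surface $\Sigma$ of the test. We do this so that $b_1$ is the circle of degree one over $\partial_1$. On each circle $b$ we take the base point to be a lift of some $p_i$. We write $\deg b$ for the degree of the circle, so that $\sum_b\deg b=3d$.

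Number the sheets over each $p_i$ from $1$ to $d$, with $b_1$ on sheet $1$. Take $B_1$ and $B_2$ of the same rank $r=10$, use the same $f$ at both levels, and take
\[\ell\geq4E_\Sigma+12d+4.\]
For $n\geq24d$ write
\[F=F_n=F^{(1)}*\cdots*F^{(d)}*F',\]
where each \emph{block} $F^{(s)}$ is a copy of $A*B_1*B_2$. We use the superscript $(s)$ for subgroups of the block $F^{(s)}$.

We define $c_1,c_2,c_3\in\Aut(F)$ as follows. Each is the identity on $F'$. Suppose that the lift of $\partial_i$ starting on sheet $s$ ends on sheet $s'$. Then $c_i$ maps $F^{(s')}$ onto $F^{(s)}$. It does so by $\hat c_b$ if this lift starts at a base point $b$ of $\Sigma$, and by the identity otherwise.

By Proposition \ref{prop:test}(a), $\hat c_b$ does not depend on $w$ when $b\neq b_1$. So $c_2$ and $c_3$ do not depend on $w$.

\begin{prop}\label{prop:pants}
Let $N$ be large. If $w=1$, then $P$ has a representation in $\Aut(F)$ with boundary values $c_1,c_2,c_3$. If it has such a representation in $\Out(F)$, then $w=1$.
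\end{prop}

\begin{proof}
Suppose that $w=1$, and take the representation $\hat\rho$ of $\Sigma$ given by Lemma \ref{lem:positive}. Extend it to paths between any two lifts of the $p_i$, by giving the value $1$ to each lift of a loop $\partial_i$ that does not start at a base point of $\Sigma$. The remaining lifts of the $\partial_i$ then have the values $\hat c_b$. Let $\alpha$ be a path in $P$. If its lift $\tilde\alpha$ goes from sheet $s$ to sheet $s'$, let $\alpha$ map $F^{(s')}$ onto $F^{(s)}$ by $\hat\rho(\tilde\alpha)$. This is a representation of $P$ with boundary values $c_1,c_2,c_3$.

Conversely, let $\rho$ be a representation of $P$ in $\Out(F)$ with these boundary values. We pull it back to $\Sigma$ and keep the same name. If $b$ lies over $\partial_i$, then $\rho(\partial_b)=c_i^{\deg b}$. Fix a level $j\in\{1,2\}$.

\medskip\noindent\underline{Step 1: an invariant family.}
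The automorphisms $\hat c_b$ act trivially on homology. So each $c_i$ acts on $H_1(F;\Q)$ by permuting the blocks, and Lemma \ref{lem:linear} applies to the action of $\rho(\pi)$.

In $W_0$, every vector fixed by $\gamma_1$ is fixed by $\pi_1(\Sigma,b_1)$, because these have the same orbits on the sheets. So the same is true in $H_1(F;\Q)$. Now $c_1$ fixes the subspace $U=H_1(B_j^{(1)};\Q)$ pointwise. Hence so does $\rho(\pi_1(\Sigma,b_1))$.

We can therefore define $U_b=\rho(\alpha)^{-1}U$, for any path $\alpha$ in $\Sigma$ from $b_1$ to $b$. Let $\cC_b$ be the family of free factors that span $U_b$. These families satisfy the hypothesis of Proposition \ref{prop:arcs}.

\medskip\noindent\underline{Step 2: angles.}
Let $b$ lie over $\partial_i$. We can write $c_i^{\deg b}$ as a product of automorphisms of the individual blocks, followed on the right by a permutation of the blocks. The automorphism of $F^{(s)}$ is a power $\hat c_{b'}^{\,m}$, with $0\leq m\leq d$, where $b'$ is the circle over $\partial_i$ that contains sheet $s$.

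Expand these automorphisms by \eqref{eq:star} and \eqref{eq:word}. The factors associated to the powers of $f$ are the letters of the paths $\partial_{b'}^{\,m}$, at both levels and in the various blocks. Letters of different levels or blocks span different subspaces of homology. Together with Lemma \ref{lem:letters}, this shows that they are all distinct. So Lemma \ref{lem:angles} computes all the angles.

Say that $b$ \emph{has type} $b'$ if $U_b=H_1(B_j^{(s)};\Q)$ for a sheet $s$ on the circle $b'$, where $b'$ lies over the same $\partial_i$. A circle has at most one type, and $b_1$ has type $b_1$.

If $b$ has type $b'$, then $c_i^{\deg b}$ preserves $U_b$, so it preserves the block $F^{(s)}$. Hence $\deg b'$ divides $\deg b$. The factors of $\cC_b$ whose angle is not $O(1)$ are then the level $j$ letters of $\partial_{b'}^{\,\deg b/\deg b'}$ in that block. They are marked in their natural order, by \eqref{eq:order}.

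If $b$ has no type, then $\cC_b$ contains no letter of level $j$. The two levels use different exponents, so no angle on $b$ is within $O(1)$ of $\lambda\wt(v)$, for any interior vertex $v$ and its level $j$ weight.

\medskip\noindent\underline{Step 3: every circle occurs as a type.}
Let $b'\neq b_1$. Choose an edge $e$ of the unsubdivided spine that $b'$ shares with $b_1$. The passage of $\partial_{b_1}$ along $e$ gives $\ell$ marked points on $b_1$, one for each interior vertex of $e$. More than $12d$ of them are endpoints of arcs.

By Step 2 and Proposition \ref{prop:arcs}(3), each of these arcs ends on a circle that has a type. It ends at the letter of the same interior vertex, in another passage along $e$. The circles that have a type contain at most $6d$ passages along $e$ in total. So three of the arcs end in the same passage.

Suppose that this passage ran along $e$ in the same direction as $\partial_{b_1}$. The three arcs would join two disjoint oriented intervals of $\partial\Sigma$ in an order-preserving way. A regular neighbourhood of the intervals and the arcs would have genus one, whereas $\Sigma$ is planar. So the passage runs in the opposite direction, and the circle containing it has type $b'$.

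Thus every circle occurs as a type. It follows that every circle has a type, and that $b\mapsto b'$ is a permutation of the circles. As $\deg b'$ divides $\deg b$, summing over $b$ gives $\deg b'=\deg b$ for all $b$.

\medskip\noindent\underline{Step 4: conclusion.}
For each $b$, let $t_b$ be a permutation of the blocks that takes $F^{(1)}$ to the block containing $U_b$, with $t_{b_1}=1$. For a path $\alpha$ from $b$ to $b''$, put
\[\rho'(\alpha)=t_b^{-1}\rho(\alpha)\,t_{b''}.\]
Then $\rho'$ preserves the single family $\cC_{b_1}$. The $t_b$ fix $R_0$. So, by Steps 2 and 3, $\rho'(\partial_b)$ reads $\partial_{b'}$ at level $j$ in the first block.

Choose an orientation-preserving homeomorphism of $\Sigma$ that takes each base point $b'$ to $b$. It fixes $b_1$. Pull $\rho'$ back by this homeomorphism, and apply Proposition \ref{prop:rigid}. We find that $\rho(\pi_1(\Sigma,b_1))$ preserves $A^{(1)}$. The subgroup of $\Out(A)$ that it induces is $\tau(\pi_1(\Sigma,b_1))$ when $j=1$, and $\tau_w(\pi_1(\Sigma,b_1))$ when $j=2$.

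This subgroup does not depend on $j$. By (T3), $w=1$.
\end{proof}

Let $C$ and $C'$ be the conjugacy classes of $c_2$ and $c_3$, in $\Aut(F_n)$ or in $\Out(F_n)$. By Proposition \ref{prop:pants}, $c_1^{-1}\in CC'$ if and only if $w=1$. As $c_1$ is computable from $w$, this proves the first part of Theorem \ref{thm:main} and completes its proof.

\begin{rem}
Borisov \cite{Bor} gave a group with $5$ generators, $12$ relators and unsolvable word problem. With this choice $\mu=18$ and $d=19$, so the first part of Theorem \ref{thm:main} holds for $n\geq24d=456$.
\end{rem}

\end{document}
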